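\documentclass[11pt,english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{babel}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\asdim}{\operatorname{asdim}}

\begin{document}
\title{Garside groups and asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Garside group has finite asymptotic dimension, with a bound that depends only on the length of the Garside element. It follows that all Artin groups of spherical type or of type FC have finite asymptotic dimension.
\end{abstract}

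\section{Introduction}
Asymptotic dimension is the large scale analogue of covering dimension, introduced by Gromov \cite{gromov}. A metric space has asymptotic dimension at most $D$ if, for every $n$, it can be cut into pieces of uniformly bounded diameter so that no set of diameter at most $n$ meets more than $D+1$ pieces. The invariant owes much of its interest to the work of Yu on the Novikov conjecture \cite{yu}. Deciding whether it is finite is a basic problem for each class of non-positively curved groups, and for Artin groups. In this paper, we solve the problem for Garside groups.

\begin{thmA}\label{thm_groups}
Let $G$ be a Garside group with Garside element $\Delta\neq 1$, and let $h$ be the maximal length of a decomposition of $\Delta$ into atoms. Then the asymptotic dimension of $G$ is less than $(19h^{2})^{h+1}$.
\end{thmA}

The proof uses only the divisibility order and the multiplication by $\Delta$. It applies to every Garside lattice, that is, to every lattice with an automorphism that behaves like this multiplication (Definition \ref{def_lattice}). Neither a group action nor local finiteness is needed, and the pieces have almost linear size.

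\begin{thmA}\label{thm_lattices}
Let $L$ be a Garside lattice of height at most $h$. For every integer $n\geq 1$ there is a partition of $L$ such that:\\
$(i)$ every subset of diameter at most $n$ meets at most $(19h^{2})^{h+1}$ parts;\\
$(ii)$ every part has diameter at most $Cn\log (2n)$, where $C$ depends only on $h$.
\end{thmA}

One step of our proof has a parallel in the work of Chouraqui \cite{chouraqui} on the structure groups of solutions of the Yang-Baxter equation. She computes the complement by means of the bijections that define the solution. An atom carried along a word by reversing then remains an atom until it is absorbed, and two surviving atoms never merge. In this way she relates the length of $\Delta$ to the homological dimension. In a general Garside monoid there are no such bijections, but a simple element carried along a word remains simple. This is enough to bound by $h$ the number of directions that can be left behind (Lemma \ref{lem_transport}). We approach an element $y$ along a normal form, stop at a place where one direction comes close to its end, leave this direction behind, and start again. After at most $h$ stops we arrive near $y$. The difficulty is to choose the stops so that all the neighbours of $y$ together use boundedly many of them, although a stop may be arbitrarily far from $y$.

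Let us recall the closest earlier results. Bell and Fujiwara \cite{bell_fujiwara} prove that the Artin groups of types $A_{n}$, $B_{n}$, $\widetilde{A}_{n}$ and $\widetilde{C}_{n}$ have finite asymptotic dimension. Bestvina, Bromberg and Fujiwara \cite{bbf} prove it for mapping class groups, and hence for their subgroups. Both proofs rest on curve graphs of surfaces. To our knowledge, the question was open for the types $E_{6}$, $E_{7}$ and $E_{8}$. These groups are linear, so they have finite decomposition complexity \cite{gty}, but linearity does not bound the asymptotic dimension, as $\mathbb{Z}\wr\mathbb{Z}$ shows. On the geometric side, finiteness is due to Lang and Schlichenmaier for Euclidean buildings \cite{lang} and to Wright for finite-dimensional CAT(0) cube complexes \cite{wright}. Like Wright, we make our choices recursively from a base point. However, a Garside lattice need not be modular, and it comes with neither apartments nor hyperplanes. Garside groups are Helly by a theorem of Huang and Osajda \cite{huang_osajda}. We do not settle the problem for all Helly groups or for all Artin groups, and we do not expect our bound to be sharp.

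The paper has five sections. Section $2$ contains the definitions. In section $3$, we study the times at which two normal paths separate. In section $4$, we show how to choose one stop. In section $5$, we iterate this choice to prove both theorems, and we apply them to Artin groups.

\section{Garside groups and Garside lattices}
\subsection{Garside lattices}
The following point of view on Garside structures is that of Haettel and Huang \cite{hh_lattices}, with a finiteness condition adapted to our purpose.

\begin{defn}\label{def_lattice}
Let $L$ be a lattice with an order automorphism, whose $k$th power is written $x\mapsto x+k$ for $k\in\mathbb{Z}$. Let $h\geq 1$ be an integer. We call $L$ a \emph{Garside lattice of height at most $h$} if, for all $x,y\in L$:\\
- $x\leq x+1$;\\
- $y\leq x+k$ for some $k$;\\
- every chain in the interval $[x,x+1]$ has at most $h+1$ elements.\\
We give $L$ the metric $d(x,y)=\min\{k\geq 0 : x-k\leq y\leq x+k\}$.
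\end{defn}

We refer to \cite{deh_paris,deh} for Garside monoids and for the standard facts in the next example. As in these papers, a Garside element has finitely many divisors, which are called the \emph{simple} elements.

\begin{ex}\label{ex_group}
Let $G$ be the group of fractions of a Garside monoid $M$ with Garside element $\Delta\neq 1$. Write $x\leq y$ if $x^{-1}y\in M$. This is a lattice order on $G$, and $x+1=x\Delta$ defines an automorphism of it, since $\Delta^{-1}M\Delta=M$. Every element lies below a power of $\Delta$, and $[x,x+1]$ is isomorphic to the lattice of simple elements. So $G$ is a Garside lattice of height at most $h$, with $h$ as in Theorem \ref{thm_groups}.

The metric $d$ is left invariant, and the simple elements are at distance at most $1$ from the identity. If $d(1,g)\leq k$, then $\Delta^{k}g$ divides $\Delta^{2k}$, so it is a product of $2k$ simple elements. Hence $d$ is bi-Lipschitz equivalent to a word metric on $G$.
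\end{ex}

\subsection{Asymptotic dimension}
An \emph{$(n,R,N)$-partition} of a metric space is a partition into sets of diameter at most $R$ such that every subset of diameter at most $n$ meets at most $N$ parts. A space $X$ satisfies $\asdim X<N$ if and only if it has an $(n,R,N)$-partition for every $n$ and some $R=R(n)$. The asymptotic dimension of a finitely generated group is that of any of its word metrics.

\begin{lem}\label{lem_compact}
If every finite subset of a metric space $X$ has an $(n,R,N)$-partition, then so does $X$.
\end{lem}
\begin{proof}
For a finite set $F\subseteq X$, let $C_{F}$ be the set of relations on $X$ whose restriction to $F$ is the equivalence relation of an $(n,R,N)$-partition. The sets $C_{F}$ are closed and non-empty in the compact space $\{0,1\}^{X\times X}$, and $C_{F\cup F'}\subseteq C_{F}\cap C_{F'}$. So they have a common element, which defines the required partition.
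\end{proof}

\section{Normal paths}
From now on, $L$ is a Garside lattice of height at most $h$. In this section and the next, we fix a base point $x\in L$. Intervals of numbers are always intervals of integers.

\subsection{Separation of normal paths}
For $u\geq x$, the \emph{normal path} to $u$ is the sequence $\gamma_{t}=u\wedge(x+t)$, $t\geq 0$. It starts at $x$ and is eventually equal to $u$. Since $\gamma_{t-1}+1=(u+1)\wedge(x+t)$, we have
\begin{equation}\label{eq_step}
\gamma_{t-1}\leq\gamma_{t}\leq\gamma_{t-1}+1 .
\end{equation}
In a Garside group, the steps of this path are the factors of the greedy normal form of $x^{-1}u$.

For $x\leq u\leq u'$, let $\sep(u,u')$ be the least $t$ such that $u'\wedge(x+t)\not\leq u$, and let it be $\infty$ if $u=u'$. Then $\sep(u,u')\geq 1$, and the normal paths to $u$ and $u'$ agree exactly at the times $t<\sep(u,u')$. At these times they also agree with the normal path to any element of $[u,u']$. It follows that
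\begin{equation}\label{eq_min}
\sep(u,u'')=\min\{\sep(u,u'),\sep(u',u'')\}\qquad\text{for } x\leq u\leq u'\leq u''.
\end{equation}
In particular, $\sep(u,u')$ does not increase when the interval $[u,u']$ is enlarged.

We shall repeatedly use the fact that an element below $a+1$ remains below $a'+1$ for all $a'\geq a$. In a Garside monoid, this is the fact that the complement $w\setminus s$ of a simple element $s$ is simple for every $w$. It allows us to bring steps taken at different places into a single interval $[a,a+1]$, where they are counted by the following lemma.

\begin{lem}\label{lem_transport}
Let $a\leq w_{0}\leq w_{1}\leq\dots\leq w_{k}$. Assume that for each $i\in[1,k]$ there is an element $e_{i}\leq w_{i}\wedge(a+1)$ with $e_{i}\not\leq w_{i-1}$. Then $k\leq h$.
\end{lem}
\begin{proof}
The elements $w_{i}\wedge(a+1)$, $0\leq i\leq k$, form a strictly increasing chain in $[a,a+1]$.
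\end{proof}

\begin{lem}\label{lem_above}
Let $x\leq w_{0}\leq w_{1}\leq\dots\leq w_{k}$. If the numbers $t_{i}=\sep(w_{0},w_{i})$, $1\leq i\leq k$, are finite and distinct, then $k\leq h$.
\end{lem}
\begin{proof}
We have $t_{1}>\dots>t_{k}$. Let $\gamma$ be the normal path to $w_{0}$, and put $a=\gamma_{t_{1}-1}$ and $e_{i}=w_{i}\wedge(x+t_{i})$. The normal path to $w_{i}$ agrees with $\gamma$ at time $t_{i}-1$, so $e_{i}\leq\gamma_{t_{i}-1}+1\leq a+1$ by (\ref{eq_step}). The normal path to $w_{i-1}$ agrees with $\gamma$ at time $t_{i}$. So $e_{i}\leq w_{i-1}$ would give $e_{i}\leq\gamma_{t_{i}}\leq w_{0}$, against the definition of $t_{i}$. Now apply Lemma \ref{lem_transport}.
\end{proof}

\subsection{Live steps}
Lemma \ref{lem_above} controls the paths to elements above a given one. The paths to elements below it may branch off at arbitrarily many different times, and we need to keep track of these times. In this subsection, we fix $u\geq x$ and its normal path $\gamma$.

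\begin{defn}
A time $t\in[1,b]$ is \emph{live at time $b$} if $\gamma_{t}\not\leq\gamma_{t-1}\vee(\gamma_{b}-1)$. We denote by $A(b)$ the set of times that are live at time $b$, so that $A(0)=\emptyset$.
\end{defn}

The set $A(b)$ depends only on $\gamma_{0},\dots,\gamma_{b}$.

\begin{ex}
Let $L=\mathbb{Z}^{2}$, where $+1$ is the translation by $(1,1)$. Let $x=(0,0)$ and $u=(5,2)$. The normal path goes through $(1,1)$, $(2,2)$, $(3,2)$, $(4,2)$, $(5,2)$, and $A(4)=\{2,4\}$. These are the last times, up to time $4$, at which each of the two coordinates has moved.
\end{ex}

\begin{lem}\label{lem_live}
$(i)$ The set $A(b)$ has at most $h$ elements.\\
$(ii)$ If $t\in A(b)$ and $t\leq b'\leq b$, then $t\in A(b')$.
\end{lem}
\begin{proof}
The elements $\gamma_{t}\vee(\gamma_{b}-1)$, $0\leq t\leq b$, form a non-decreasing sequence in $[\gamma_{b}-1,\gamma_{b}]$, which increases strictly at each $t\in A(b)$. This gives $(i)$. Part $(ii)$ holds because $\gamma_{b'}\leq\gamma_{b}$.
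\end{proof}

For $s\geq 0$, put
\[
u^{(s)}=x\vee(u-s),\qquad r(s)=\sep(u^{(s)},u).
\]
So $r(s)$ is the first time at which $\gamma$ is not below $u^{(s)}$, and $\infty=r(0)\geq r(1)\geq r(2)\geq\cdots$. For $S\geq 1$, we call the finite numbers among $r(1),\dots,r(S)$ the \emph{$S$-records}.

\begin{lem}\label{lem_record}
$(i)$ If $t$ is an $S$-record, then $\gamma_{t}\not\leq\gamma_{t-1}\vee u^{(S)}$.\\
$(ii)$ If $r(S)\leq b<\infty$, then the largest $S$-record in $[1,b]$ belongs to $A(b)$.
\end{lem}
\begin{proof}
If $t=r(s)$ with $s\leq S$, then $\gamma_{t-1}\vee u^{(S)}\leq u^{(s)}$ and $\gamma_{t}\not\leq u^{(s)}$. This proves $(i)$.

For $(ii)$, let $s\in[1,S]$ satisfy $r(s)\leq b<r(s-1)$. The record in question is $t=r(s)$. We have $\gamma_{b}\leq u^{(s-1)}$, so $\gamma_{b}-1\leq(x-1)\vee(u-s)\leq u^{(s)}$. Hence $\gamma_{t-1}\vee(\gamma_{b}-1)\leq u^{(s)}$, whereas $\gamma_{t}\not\leq u^{(s)}$.
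\end{proof}

Two consecutive records can be arbitrarily far apart in time. We now define $h$ other ways of measuring time, which can be read from the path. For $v\in[1,h]$, let $a_{v}(b)$ be the $v$th smallest element of $A(b)$, with $a_{v}(b)=\infty$ if $|A(b)|<v$. Put
\[
E_{v}=\{b\geq 1 : a_{v}(b)\neq a_{v}(b-1)\}.
\]
The set $E_{v}\cap[1,b]$ depends only on $\gamma_{0},\dots,\gamma_{b}$.

\begin{lem}\label{lem_clock}
Let $\alpha=r(S)\leq\beta<\infty$, and assume that $\alpha\notin A(\beta)$. Then there is $v\in[1,h]$ such that $1\leq|E_{v}\cap[\alpha+1,\beta]|\leq hS$.
\end{lem}
\begin{proof}
By Lemma \ref{lem_record}$(ii)$, $\alpha\in A(\alpha)$, so $A(\alpha)\neq A(\beta)$. Hence some $E_{v}$ meets $[\alpha+1,\beta]$, and we take the least such $v$. The functions $a_{1},\dots,a_{v-1}$ are constant on $[\alpha,\beta]$, so their finite values belong to $A(\alpha)\cap A(\beta)$. No $S$-record belongs to this intersection, since $\alpha\notin A(\beta)$ and the other $S$-records are greater than $\alpha$.

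Cut $[\alpha,\beta]$ into at most $S$ intervals, each of which begins with an $S$-record and contains no other one. Let $I$ be one of them, with first element $t$, and let $b\in I$. By Lemma \ref{lem_record}$(ii)$, $t\in A(b)$, and $t$ is not among the $v-1$ smallest elements of $A(b)$. So $a_{v}(b)$ is the $v$th smallest element of $A(b)\cap[1,t]$. By Lemma \ref{lem_live}, this is a subset of $A(t)$ that can only shrink as $b$ grows. Therefore $a_{v}$ is non-decreasing on $I$ and takes at most $h$ values there. Counting also a possible change at time $t$, we get $|E_{v}\cap I|\leq h$.
\end{proof}

\section{The choice of a stop}
\subsection{Interleaved sequences}
Let $Q\geq 1$. Two non-decreasing sequences of integers $\kappa=(\kappa_{-Q},\dots,\kappa_{Q})$ and $\kappa'=(\kappa'_{-Q},\dots,\kappa'_{Q})$ are \emph{interleaved} if $\kappa_{p-1}\leq\kappa'_{p}$ and $\kappa'_{p-1}\leq\kappa_{p}$ for $-Q<p\leq Q$. We need to choose a point in the range of such a sequence in a stable way. This is a deterministic form of the interior point problem of differential privacy \cite{bun}, and the choice of scale below is modelled on the smooth sensitivity of \cite{nissim}.

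\begin{lem}\label{lem_interior}
To each non-decreasing sequence of integers $\kappa$ with $\kappa_{Q}-\kappa_{-Q}\leq 2^{Q}$ one can assign an integer $\mu(\kappa)\in[\kappa_{-Q},\kappa_{Q}]$, so that $\mu$ takes at most $8$ values on every family of pairwise interleaved sequences.
\end{lem}
\begin{proof}
Let $j=j(\kappa)$ be the least integer $j\geq 0$ such that $\kappa_{q}-\kappa_{-q}\leq 2^{j+q}$ for all $q\in[1,Q]$. The interval $[\kappa_{-Q},\kappa_{Q}]$ contains a multiple of $2^{j}$. This is clear if $j=0$. Otherwise, $\kappa_{q}-\kappa_{-q}>2^{j-1+q}\geq 2^{j}$ for some $q$, by minimality. As the interval also contains $\kappa_{0}$, we can choose in it a multiple $\mu(\kappa)$ of $2^{j}$ with $|\mu(\kappa)-\kappa_{0}|<2^{j}$.

Let $\kappa$ and $\kappa'$ be interleaved, and let $j=j(\kappa)$. For $q<Q$ we have
\[
\kappa'_{q}-\kappa'_{-q}\leq\kappa_{q+1}-\kappa_{-q-1}\leq 2^{j+1+q},
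\]
and $\kappa'_{Q}-\kappa'_{-Q}\leq 2^{Q}$ by assumption. So $j(\kappa')\leq j+1$, and $j$ takes at most two values on the family. If $j(\kappa')=j$, then $|\kappa_{0}-\kappa'_{0}|\leq\kappa_{1}-\kappa_{-1}\leq 2^{j+1}$, so $|\mu(\kappa)-\mu(\kappa')|<4\cdot 2^{j}$. Thus each value of $j$ gives at most four values of $\mu$.
\end{proof}

\subsection{One stop}
Fix an integer $n\geq 1$. Let $Q\geq 1$ be the least integer such that
\begin{equation}\label{eq_Q}
hmn\leq 2^{Q},\qquad\text{where } m=h+2+2Q .
\end{equation}
Then $m\leq C'\log(2n)$, where $C'$ depends only on $h$.

\begin{prop}\label{prop_stop}
One can assign to each $z\in L$ an element $f_{x}(z)$ with $x\leq f_{x}(z)\leq x\vee z$, and one of the labels \emph{final} and \emph{non-final}, so that the following holds.\\
$(i)$ If $z$ is final, then $f_{x}(z)=x\vee z$.\\
$(ii)$ If $z$ is non-final, then there is $e\in L$ such that
\[
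e\leq f_{x}(z)+1,\qquad e\leq x\vee(z+mn),\qquad e\not\leq f_{x}(z)\vee(z-mn).
\]
$(iii)$ On every set of diameter at most $n$, the pair formed by $f_{x}(z)$ and the label takes at most $19h^{2}$ values.
\end{prop}
\begin{proof}
For $k\in\mathbb{Z}$, put $u_{k}=x\vee(z+kn)$. Let $\gamma$ be the normal path to $u_{0}$, and for $q\geq 1$ put $\theta_{q}=\sep(u_{-q},u_{q})$. The sequence $\theta_{q}$ is non-increasing. We use primes for the objects attached to a second element $z'$. If $d(z,z')\leq n$, then
\begin{equation}\label{eq_neighbours}
u_{k-1}\leq u'_{k}\leq u_{k+1}\qquad\text{for all }k.
\end{equation}
We define $f_{x}(z)$ by cases, using only $x$ and $z$. In each case, we count the values taken on an arbitrary set $Z$ of diameter at most $n$.

\medskip
\noindent\emph{Case 1: $\theta_{q}=\theta_{q+1}$ for some $q\in[1,h+1]$.} Take the least such $q$. If $\theta_{q}=\infty$, we declare $z$ final and put $f_{x}(z)=u_{0}$. If $t=\theta_{q}$ is finite, we declare $z$ non-final and put $f_{x}(z)=\gamma_{t-1}$. The normal paths to $u_{-q}$ and $u_{q}$ both pass through $\gamma_{t-1}$ at time $t-1$. So the element $e=u_{q}\wedge(x+t)$ satisfies $e\leq\gamma_{t-1}+1$ and $e\leq u_{m}$. Moreover $e\not\leq u_{-q}$, while $\gamma_{t-1}\vee(z-mn)\leq u_{-q}$. This gives $(ii)$.

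Let $z,z'\in Z$ be in this case with the same $q$. By (\ref{eq_neighbours}), $\theta'_{q}\geq\theta_{q+1}=\theta_{q}$, so $\theta'_{q}=\theta_{q}$ by symmetry. Both $u_{0}$ and $u'_{0}$ lie in $[u_{-q},u_{q}]$, so $\gamma$ and $\gamma'$ agree at all times less than $\theta_{q}$. Hence $z$ and $z'$ have the same label and the same image. Case 1 gives at most $h+1$ values on $Z$.

\medskip
\noindent\emph{Case 2: $\theta_{1}>\theta_{2}>\dots>\theta_{h+2}$.} We declare $z$ non-final. We use the notation of section $3.2$ with $u=u_{0}$ and $S=mn$. Since $u^{(s)}=x\vee(x-s)\vee(z-s)=x\vee(z-s)$, we have $u^{(kn)}=u_{-k}$. Put
\[
T_{k}=r(kn)=\sep(u_{-k},u_{0}).
\]
We shall choose an $S$-record $t$ and put $f_{x}(z)=\gamma_{t-1}$. Then $(ii)$ holds with $e=\gamma_{t}$, by (\ref{eq_step}) and Lemma \ref{lem_record}$(i)$.

By (\ref{eq_min}), $\theta_{q}=\min\{T_{q},\sep(u_{0},u_{q})\}$. The $h+1$ numbers $\theta_{2},\dots,\theta_{h+2}$ are finite and distinct. So Lemma \ref{lem_above} implies that $\theta_{q}=T_{q}$ for some $q\in[2,h+2]$, and therefore
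\begin{equation}\label{eq_early}
T_{h+2}<\theta_{1}.
\end{equation}
For $p\in[-Q,Q]$, put $t_{p}=T_{h+2+Q-p}$. This is a non-decreasing sequence of finite numbers, going from $\alpha=T_{m}=r(S)$ to $\beta=T_{h+2}$. Any two elements $z,z'\in Z$ in Case 2 have the following properties.

(a) \emph{The paths $\gamma$ and $\gamma'$ agree on $[0,\beta]$.} Indeed, $u_{0}$ and $u'_{0}$ lie in $[u_{-1},u_{1}]$, and $\beta<\theta_{1}$ by (\ref{eq_early}).

(b) \emph{The sequences $(t_{p})$ and $(t'_{p})$ are interleaved.} Indeed, for $k\geq h+2$ we get from (\ref{eq_neighbours}) and (\ref{eq_min}) that
\[
T'_{k}\geq\sep(u_{-k-1},u_{1})=\min\{T_{k+1},\sep(u_{0},u_{1})\}=T_{k+1},
\]
because $T_{k+1}\leq\beta<\theta_{1}\leq\sep(u_{0},u_{1})$. The other inequality follows by symmetry.

By (a), the paths $(\gamma_{0},\dots,\gamma_{\beta})$ of the elements of $Z$ in Case 2 are initial segments of a single sequence $\Gamma$. The sets $A(b)$ and $E_{v}\cap[1,b]$ with $b\leq\beta$ can be read from $\Gamma$. The record $t$ will be chosen in $[\alpha,\beta]$, so $f_{x}(z)=\Gamma_{t-1}$ and it is enough to count the values of $t$.

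\medskip
\noindent\emph{Case 2a: $\alpha\in A(\beta)$.} We choose $t=\alpha$. To count, fix an element $z'\in Z$ in this case, if there is one, and let $b=t'_{0}$. For every $z\in Z$ in this case, (b) gives $\alpha\leq t_{-1}\leq b\leq t_{1}\leq\beta$. So $\alpha\in A(b)$ by Lemma \ref{lem_live}$(ii)$. Case 2a gives at most $h$ values on $Z$.

\medskip
\noindent\emph{Case 2b: $\alpha\notin A(\beta)$.} Let $v$ be the least index that satisfies the conclusion of Lemma \ref{lem_clock}, and put $\kappa_{p}=|E_{v}\cap[1,t_{p}]|$. By (\ref{eq_Q}),
\[
1\leq\kappa_{Q}-\kappa_{-Q}\leq hmn\leq 2^{Q},
\]
so Lemma \ref{lem_interior} applies. Let $\nu=\max\{\mu(\kappa),\kappa_{-Q}+1\}$. Then $\nu$ is $\mu(\kappa)$ or $\mu(\kappa)+1$, and $\kappa_{-Q}<\nu\leq\kappa_{Q}$. Hence the $\nu$th smallest element $b$ of $E_{v}$ lies in $[\alpha+1,\beta]$. We choose for $t$ the largest $S$-record in $[1,b]$. By Lemma \ref{lem_record}$(ii)$, $t\in A(b)$.

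There are at most $h$ values of $v$. For the elements of $Z$ with a given $v$, the sequences $\kappa$ are pairwise interleaved, by (a) and (b). So they give at most $16$ values of $\nu$. The pair $(v,\nu)$ and the sequence $\Gamma$ determine $b$ and $A(b)$, which leaves at most $h$ values of $t$. Case 2b gives at most $16h^{2}$ values on $Z$.

\medskip
The total is at most $16h^{2}+2h+1\leq 19h^{2}$, and this proves $(iii)$.
\end{proof}

\section{Garside groups have finite asymptotic dimension}
\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm_lattices}]
Fix $n$, let $m$ be as in (\ref{eq_Q}), and put
\[
R=(2h+1)mn,\qquad N=(19h^{2})^{h+1}.
\]
We show that $L$ has an $(n,R,N)$-partition. Every finite subset of $L$ has a lower bound. So by Lemma \ref{lem_compact} it is enough to treat $V=\{y\in L: y\geq o\}$, for an arbitrary $o\in L$.

Let $y\in V$. We start from $x_{0}=o$ and define, in round $j=0,1,2,\dots$,
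\[
z_{j}=y-(2j+1)mn,\qquad x_{j+1}=f_{x_{j}}(z_{j}).
\]
We stop after the first round $j$ in which $z_{j}$ is final for the base point $x_{j}$, and we then put $c(y)=x_{j+1}$. By induction, $x_{0}\leq x_{1}\leq\dots\leq y$.

We claim that the process stops in one of the rounds $0,\dots,h$. Assume that it does not, and put $U_{j}=x_{j}\vee(y-2jmn)$ for $0\leq j\leq h+1$. Since $x_{j+1}\leq x_{j}\vee z_{j}\leq U_{j}$, we have
\[
x_{h+1}\leq U_{h+1}\leq U_{h}\leq\dots\leq U_{0}.
\]
For each $j\in[0,h]$, Proposition \ref{prop_stop}$(ii)$ gives an element $e_{j}$ with
\[
e_{j}\leq x_{j+1}+1\leq x_{h+1}+1,\qquad e_{j}\leq U_{j},\qquad e_{j}\not\leq U_{j+1}.
\]
This contradicts Lemma \ref{lem_transport}, applied with $a=x_{h+1}$ and $k=h+1$.

So $c(y)=x_{j}\vee z_{j}$ for some $j\leq h$, and hence $c(y)\leq y\leq c(y)+R$. Each fibre of $c$ therefore has diameter at most $R$.

Let $Y\subseteq V$ have diameter at most $n$. Consider the elements of $Y$ that reach round $j$ with a given sequence $x_{0},\dots,x_{j}$. Their points $z_{j}$ form a set of diameter at most $n$. So by Proposition \ref{prop_stop}$(iii)$, round $j$ has at most $19h^{2}$ outcomes for them. As there are at most $h+1$ rounds, $c$ takes at most $N$ values on $Y$. The fibres of $c$ form an $(n,R,N)$-partition of $V$.
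\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_groups}]
By Example \ref{ex_group}, $G$ is a Garside lattice of height at most $h$, and its metric is bi-Lipschitz equivalent to a word metric. Theorem \ref{thm_lattices} gives $\asdim G<(19h^{2})^{h+1}$.
\end{proof}

\subsection{Artin groups and braid groups}
We use three permanence properties of finitely generated groups. Finite asymptotic dimension passes to finitely generated subgroups and to direct products of two groups. By a theorem of Bell and Dranishnikov \cite{bell_dran}, it also passes from two groups to any amalgamated product of them.

An Artin group is of \emph{type FC} if each of its standard parabolic subgroups with no label $\infty$ is of spherical type. Following \cite{hh_new}, it is of \emph{cyclic type} if its Dynkin diagram is a cycle with no label $\infty$ and all its proper standard parabolic subgroups are of spherical type.

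\begin{cor}
The following groups have finite asymptotic dimension:\\
$(i)$ the Artin groups of spherical type and the braid groups of irreducible well-generated complex reflection groups;\\
$(ii)$ the Artin groups of cyclic type;\\
$(iii)$ the Artin groups in which every standard parabolic subgroup with no label $\infty$ is a direct product of Artin groups of spherical or cyclic type, and in particular the Artin groups of type FC.
\end{cor}
\begin{proof}
The groups in $(i)$ are Garside, by \cite{deh_paris} and \cite{bessis} respectively. If $A$ is of cyclic type, then $A\times\mathbb{Z}$ is Garside by \cite{hh_new}. So $(i)$ and $(ii)$ follow from Theorem \ref{thm_groups}.

For $(iii)$, we argue by induction on the size of the standard generating set $X$ of the group $A_{X}$. If no label is $\infty$, we apply $(i)$ and $(ii)$. Otherwise, let $s,t\in X$ be joined by the label $\infty$. By \cite{lek}, the natural map $A_{Y}\rightarrow A_{X}$ is injective for every $Y\subseteq X$. So the presentation of $A_{X}$ shows that it is the amalgamated product of $A_{X-\{s\}}$ and $A_{X-\{t\}}$ over $A_{X-\{s,t\}}$. Both factors satisfy the hypothesis of $(iii)$, and we conclude by induction and \cite{bell_dran}.
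\end{proof}

\begin{rem}
Theorem \ref{thm_lattices} applies in the same way to any finitely generated group with a metrically proper isometric action on a Garside lattice of finite height, since an orbit map is then a coarse embedding. The action need not be free or cocompact.
\end{rem}

\end{document}
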